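# Free energy analyticity of three-dimensional compact QED and of the discrete Gaussian model at all couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $U(1)$ lattice gauge theory on $\mathbb Z^3$ with the Villain action has no phase transition: its free energy is analytic at every coupling. The same holds at every temperature for the discrete Gaussian model and the Villain Coulomb gas in any dimension $d\ge3$. All three results follow from a zero-free disc, uniform in the volume, for the partition function of the discrete Gaussian model. The main ingredient is a linear bound on the volume of the sign clusters attached to a set of sources.

## 1. Preface

### 1.1. A gauge theory with a single phase

Polyakov argued that $U(1)$ lattice gauge theory (*compact QED*) confines in three dimensions however weak the coupling, because its monopoles always form a plasma [Pol77, BMK77]. The theory is therefore expected to have a single phase, in contrast with its four-dimensional counterpart [Gut80, FS82]. In thermodynamic terms, the free energy should be analytic on the whole coupling axis.

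### 1.2. Background on compact QED

At strong coupling, analyticity and confinement follow from a convergent expansion [OS78]. For the Villain action, Göpfert and Mack [GM82] constructed an expansion at weak coupling, and deduced confinement at all couplings from a correlation inequality. Their work is also credited with exponential decay of correlations at all couplings; see [KP17, Section 7]. The area law was recently extended to the Wilson action [Tom26].

These results do not exclude a transition between two confining phases. For example, correlations may decay exponentially on both sides of a first-order transition. To our knowledge, analyticity was known only where an expansion converges.

### 1.3. Background on the discrete Gaussian model and the Coulomb gas

The Villain gauge theory is dual to the discrete Gaussian model, an integer-valued height function, and hence to a lattice Coulomb gas. In two dimensions, these last two models do have a phase transition [FS81]. For $d\ge3$, Gaussian domination [FP78] shows that the heights are localised at every temperature. Localisation is also the main obstacle to analyticity: there is one phase for each integer, and a droplet of one phase inside another has only a surface-order cost.

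### 1.4. Analyticity beyond perturbation theory

We deduce analyticity from an exponential bound on the volume of a random set that separates the system into independent parts. This technique was developed by Ott [Ott20], and by D'Alimonte and Lammers [DL26], whose results cover the localised phase of the planar discrete Gaussian model. Their sets come from monotone dynamics with a unique invariant measure. Ours follow the walls of droplets and leave the interiors unexplored, as in Pirogov–Sinai theory and in work on supercritical percolation [GP23]. We conclude by an induction on the volume in the tradition of Dobrushin and Shlosman [DS87]; see also [SS26].

## 2. Main results

Throughout, $d\ge3$ and $\Lambda_n:=(-n,n)^d\cap\mathbb Z^d$. We write $x\sim y$ for nearest neighbours. Two sites are *$*$-adjacent* if they are at $\ell^\infty$-distance one. Functions on a finite set $V\subset\mathbb Z^d$ are extended by zero, and $|\nabla h|^2:=\sum_e(\nabla_eh)^2$, the sum running over all edges of $\mathbb Z^d$.

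### 2.1. Free energy of compact QED

**Definition 2.1 (Villain gauge theory).** Let $d=3$ and $b>0$. Consider the complex formed by the unit cubes centred at the sites of $\Lambda_n$. Assign an angle to each of its edges, and let $\theta_p$ be the oriented sum around the plaquette $p$. With $d\theta$ the normalised Haar measure, set
$$Z^{\rm QED}_{n,b}:=\int\prod_p\sum_{k\in\mathbb Z}e^{-\frac b2(\theta_p+2\pi k)^2}\,d\theta .$$

**Theorem 2.2 (Compact QED has no phase transition).** *The free energy $\mathfrak f_{\rm QED}(b):=\lim_n|\Lambda_n|^{-1}\log Z^{\rm QED}_{n,b}$ is analytic on $(0,\infty)$.*

The proof uses the Gaussian form of the dual weights, and does not cover the Wilson action.

### 2.2. Free energy of the discrete Gaussian model and of the Coulomb gas

**Definition 2.3.** For $V$ finite and $\operatorname{Re}\beta>0$, and for $b>0$, set
$$Z_{V,\beta}:=\sum_{h\in\mathbb Z^V}e^{-\frac\beta2|\nabla h|^2},\qquad Z^{\rm Coulomb}_{n,b}:=\sum_{q\in\mathbb Z^{\Lambda_n}}e^{-2\pi^2b\langle q,G_nq\rangle},$$
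where $G_n$ is the inverse of $-\Delta$ on $\Lambda_n$ with Dirichlet boundary conditions.

**Theorem 2.4.** *For every $d\ge3$, the free energies*
$$\mathfrak f_{\rm DG}(\beta):=\lim_n\frac{\log Z_{\Lambda_n,\beta}}{|\Lambda_n|},\qquad \mathfrak f_{\rm Coulomb}(b):=\lim_n\frac{\log Z^{\rm Coulomb}_{n,b}}{|\Lambda_n|}$$
*are analytic on $(0,\infty)$.*

### 2.3. The partition function has no zeros near the real axis

**Theorem 2.5.** *For every $d\ge3$ and $\beta>0$ there is $z_0\in(0,\beta)$ with the following property. If $V$ is finite, $V^c$ is $*$-connected, and $z\in\mathbb C$ satisfies $|z|\le z_0$, then*
$$2^{-|V|}\le |Z_{V,\beta+z}/Z_{V,\beta}|\le2^{|V|}.$$

## 3. Proof overview and article organisation

### 3.1. Organisation of the proof of Theorem 2.5

Part I reduces the theorem to a Peierls estimate (Proposition 4.5). That estimate says that most large blocks carry an integer label $j$ such that the sign clusters of $h-j$ are small.

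Part II proves the estimate in four steps.

- **Block averages (Sections 6 and 7).** Block averages are close to integers, and their fluctuations are small along every connected set.
- **A single cluster (Section 8).** Sign clusters have finite mean. After adding a mass $t$, they have exponential tails at a rate proportional to $t$.
- **Sources (Section 9).** We add a mass $t$ and lower $\beta$ by a large multiple of $t$. To first order, this change does not penalise the clusters attached to a set of sources, except through droplets. Comparison with the exponential tails bounds their volume linearly in the sources. This is the central step.
- **Iteration (Section 10).** We apply this bound on successive shells of a block.

### 3.2. Proof of Theorems 2.2 and 2.4 conditional on Theorem 2.5

The function $Z_{V,\beta}$ is increasing in $V$, at most $C^{|V|}$, and multiplicative over non-adjacent sets. Hence $\mathfrak f_{\rm DG}$ exists. By Theorem 2.5, the functions $|\Lambda_n|^{-1}\log(Z_{\Lambda_n,\beta+z}/Z_{\Lambda_n,\beta})$ are holomorphic on $\{|z|<z_0\}$, vanish at zero, and have uniformly bounded real part. They therefore form a normal family. They converge for real $z$, so Vitali's theorem shows that $\mathfrak f_{\rm DG}$ is analytic at $\beta$.

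Poisson summation gives $Z_{\Lambda_n,1/b}=(2\pi b)^{|\Lambda_n|/2}(\det G_n)^{1/2}Z_{n,b}^{\rm Coulomb}$. Since $|\Lambda_n|^{-1}\log\det G_n$ converges, Theorem 2.4 follows.

Finally, the plaquette weight equals $(2\pi b)^{-1/2}\sum_ke^{-k^2/2b}e^{ik\theta_p}$. Integrating over $\theta$ retains the integer $2$-chains without boundary. Each is the boundary of a unique integer function on the cubes. Thus $\mathfrak f_{\rm QED}(b)=\mathfrak f_{\rm DG}(1/b)-\frac32\log(2\pi b)$. ∎

# Part I. From local labels to zero-freeness

## 4. Labels: Sign clusters and the Peierls estimate

### 4.1. Domains

A *domain* is a triple $D=(V,\alpha,m)$ with $V$ finite and $\alpha,m:V\to[0,\infty)$. It carries the probability measure
$$\mu_D(h)=\mu_{D,\beta}(h)\propto\exp\Big(-\frac\beta2|\nabla h|^2-\sum_x(\alpha_x|h_x|+m_xh_x^2)\Big),\qquad h\in\mathbb Z^V .$$
Write $D'\preceq D$ if $V'\subset V$, and $\alpha'\ge\alpha$ and $m'\ge m$ on $V'$. Call $D$ *Gaussian* if $\alpha=0$.

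The function $s\mapsto e^{-\alpha\sqrt s}$ is a Laplace transform. Hence each $\mu_D$ is a mixture of measures of Gaussian domains on $V$, in which $m$ is increased only where $\alpha>0$.

**Lemma 4.1 (Gaussian domination [FP78]).** *If $X$ is linear and $|X(g)|\le a|\nabla g|$ for all $g\in\mathbb R^V$, then $\mu_D[e^{X(h)}]\le e^{a^2/2\beta}$.*

*Proof.* We may take $D$ Gaussian. Complete the square. By Poisson summation, a Gaussian sum over a translate of a lattice is at most the sum over the lattice itself. ∎

Transience gives $|g_x|\le C|\nabla g|$, so all moments of $h_x$ are bounded uniformly in $D$. Taking $X=\sqrt{\beta/2}\sum_{e\in E}\xi_e\nabla_eh$ and integrating over standard Gaussians $\xi_e$ gives
$$\mu_D\Big[\exp\Big(\frac\beta4\sum_{e\in E}(\nabla_eh)^2\Big)\Big]\le2^{|E|}.\tag{1}$$

### 4.2. Sign clusters

Attach independent uniform variables $u_e\in[0,1]$ to the edges. For $j\in\mathbb Z$, call $xy$ *$j$-open* if $u_{xy}>e^{-2\beta(h_x-j)(h_y-j)}$. The Boltzmann weight of an edge, multiplied by the probability that it is $j$-closed, equals
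$$\exp\big(-\tfrac\beta2(|h_x-j|+|h_y-j|)^2\big).\tag{2}$$

Let $\omega$ be the set of $0$-open edges, which we simply call *open*. Let $\mathcal C_x$ be the cluster of $x$; it is a singleton if $h_x=0$. Set
$$\Gamma(A):=\bigcup_{x\in A}\mathcal C_x,\qquad W(A):=\sum_{x\in A}(1+h_x^2).$$
The *state* $\gamma$ of $\Gamma(A)$ consists of this set, its heights, and its open edges. The next lemma is standard; see [LO24, PV26].

**Lemma 4.2.**

1. *Given $|h|$, the law of $\omega$ is the FK–Ising measure with couplings $\beta|h_x||h_y|$. Given $(|h|,\omega)$, the clusters have independent uniform signs.*
2. *The law of $|h|$ satisfies the FKG lattice condition. The pair $(|h|,\omega)$ is positively associated and stochastically increasing in $D$.*
3. *Given the state $\gamma$ of $\Gamma=\Gamma(A)$, the field on $V\setminus\Gamma$ has law $\mu_{D_\gamma}$. Here $D_\gamma$ is obtained by removing $\Gamma$ and adding $\beta\sum_{x\in\Gamma,\,x\sim y}|h_x|$ to each $\alpha_y$.*

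*Proof.* The first item is the Edwards–Sokal coupling. The weight of $a=|h|$ is a product of one-site factors and an Ising partition function $Z(a)$. By Griffiths' inequalities, $\partial_{a_x}\log Z(a)=\beta\sum_{y\sim x}a_y\langle\sigma_x\sigma_y\rangle$ is increasing in $a$. This is the lattice condition. The rest of the second item follows, because the FK measure is positively associated and increasing in its couplings. The third item follows from (2). ∎

The laws of $(|h|,\omega)$ on $(\Lambda_n,0,0)$ increase to a translation-invariant law $\mu_\beta$, which dominates that of every domain.

**Lemma 4.3.** *Suppose that $D'\preceq D$, and that the two domains agree outside $A$. If $O=|h_x|$ or $O=h_xh_y$, then*
$$0\le\mu_D[O]-\mu_{D'}[O]\le\mu_D\big[|O|\,;\,\operatorname{supp}O\subset\Gamma(A)\big].$$

*Proof.* The lower bound follows from $\mu_D[h_xh_y]=\mu_D[|h_xh_y|;\,y\in\mathcal C_x]$ and monotonicity. For the upper bound, condition on the state $\gamma$ of $\Gamma(A)$, and note that $D_\gamma\preceq D'$. If $\operatorname{supp}O$ avoids $\Gamma(A)$, the conditional mean of $O$ is at most $\mu_{D'}[O]$. If it contains one site in $\Gamma(A)$ and one outside, the conditional mean is zero. ∎

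### 4.3. Statement of the Peierls estimate

All scales $r,\ell,L$ attached to blocks are powers of two. An *$r$-block* is a set $rx+\{0,\dots,r-1\}^d$ with $x\in\mathbb Z^d$. Write $\bar h_B$ for the average of $h$ over $B$, and $\bar h_r(y)$ for its average over the $r$-block containing $y$.

Let $B$ be an $L$-block with $L\ge4$. Let $3B$ and $5B$ be the concentric cubes of sides $3L$ and $5L$, and let $Q(B)$ be the set of sites within $\ell^\infty$-distance $L/2$ of $B$.

**Definition 4.4.** The *label* $j(B)$ is the integer nearest to $\bar h_B$, with ties rounded up. Let $T(B)$ be the union of the $j(B)$-open clusters of the sites of $B$. The block *passes* if:

- $T(B)\subset Q(B)$;
- $|h-j(B)|\le L$ on $T(B)$;
- $j(B)=0$ or $3B\subset V$.

It is *bad* if it does not pass, or if a $*$-adjacent block has a different label. Both properties depend only on $(h,u)$ in $3B$.

A domain is *admissible* if $m=0$, the set $V^c$ is $*$-connected, and $\alpha_y\le\beta L\cdot|\{x\in V^c:x\sim y\}|$ for all $y$.

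**Proposition 4.5 (Peierls estimate).** *For all $\beta,\delta>0$ there is $L$ such that, for every admissible $D$ and every finite set $S$ of $L$-blocks,*
$$\mu_D[\text{all blocks of }S\text{ are bad}]\le\delta^{|S|}.$$

The proof occupies Part II.

## 5. Labels: Exploration and induction

Let $C_d^n$ bound the number of $*$-connected sets of $n$ blocks containing a given block. Fix $\beta$, set $\delta:=(e^2C_d)^{-2}$, and fix $L$ as in Proposition 4.5. Constants in this section may depend on $d,\beta,L$.

A *marked domain* is an admissible domain together with a function $\zeta:V\to\mathbb R$ satisfying $\beta|\zeta|\le\alpha$. For $|z|\le\beta/2$, set
$$H_D(h):=\tfrac12|\nabla h|^2-\langle\zeta,h\rangle,\qquad\Phi(D):=\mu_D[e^{-zH_D}].$$

### 5.1. Exploring the bad blocks

Let $S_0$ be a cube of blocks whose union $K_0$ meets $V^c$. For a set $S$ of blocks, let $\partial S$ be the set of blocks outside $S$ that are $*$-adjacent to it.

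Start from $S=S_0$. As long as some block of $\partial S$ fails to pass, or has a $*$-neighbour in $\partial S$ with a different label, add the first such block to $S$, in some fixed order. Only bad blocks are added, so the procedure stops. At the end, set
$$K:=\bigcup_{B\in S}B\ \cup\bigcup_{B\in\partial S}T(B),\qquad N:=|K|+\sum_{e\cap K\ne\emptyset}(\nabla_eh)^2 .$$
The *data* of the exploration are $S$, $K$, and the values of $h$ and $u$ inside $K$.

**Lemma 5.1.** *The data determine a marked domain $D_K$ on $V\setminus K$ and a number $H_K$ with $|H_K|\le CN$, such that*
$$\Phi(D)=\mu_D\big[e^{-zH_K}\Phi(D_K)\big].\tag{3}$$
*The domain $D_K$ agrees with $D$ at all sites of $V\setminus K$ not adjacent to $K$. Moreover,*
$$\mu_D[e^{cN/|S_0|}]\le C,\qquad \operatorname{diam}\mathcal C_x\le C|S|\quad\text{for all }x\in K_0.\tag{4}$$

*Proof. Labels.* Let $\mathcal U$ be a $*$-component of the complement of $S$. We claim that $\mathcal U\cap\partial S$ is $*$-connected; the argument is Timár's [Tim13]. If not, let $X$ be one of its components. Since $S$ and $\mathcal U$ are connected, some closed path uses exactly one edge between $S$ and $X$. But each triangle uses an even number of such edges, and triangles generate all cycles of the $*$-graph modulo two. This is a contradiction.

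The blocks of $\mathcal U\cap\partial S$ therefore share a label $j_{\mathcal U}$. If $\mathcal U$ meets $V^c$, then a $*$-path in $V^c$ from $\mathcal U$ to $K_0$ visits one of these blocks. That block passes, so $j_{\mathcal U}=0$.

*Conditional law.* Let $xy$ be an edge with $x\in K$ and $y\notin K$, and let $\mathcal U$ be the component containing $y$. Then $x\in T(B)$ for some $B\in\partial S$. Since $y\in3B$, we have $B\in\mathcal U$. Hence $xy$ is $j_{\mathcal U}$-closed and $|h_x-j_{\mathcal U}|\le L$.

Conversely, any configuration with the same values inside $K$, and with these edges closed, produces the same exploration. Indeed, $3B\subset K$ for $B\in S$, and $T(B)$ is unchanged for $B\in\partial S$.

Set $g:=h-j_{\mathcal U}$ on the part of $V\setminus K$ lying in $\mathcal U$. Note that $j_{\mathcal U}=0$ at every site of $V\setminus K$ adjacent to $V^c$. By (2), the conditional law of $g$ is $\mu_{D_K}$, where
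$$\alpha^K_y:=\alpha_y+\beta\sum_{x\in K\cap V,\,x\sim y}|h_x-j_{\mathcal U}|,\qquad\zeta^K_y:=\zeta_y+\sum_{x\in K\cap V,\,x\sim y}(h_x-j_{\mathcal U}).$$
This is a marked domain. Expanding the squares on the edges leaving $K$ shows that $H_K:=H_D(h)-H_{D_K}(g)$ is determined by the data. Since $|\zeta_yh_y|\le L\sum_{e\ni y}(\nabla_eh)^2$, we have $|H_K|\le CN$. This proves (3).

*Size.* A given value of $S$ with $|S\setminus S_0|=n$ has probability at most $\delta^n$. For this value, $N$ is at most $C|S|$ plus the sum of $(\nabla_eh)^2$ over a fixed set of $C|S|$ edges. For small $c$, Cauchy–Schwarz, (1) and Jensen's inequality give
$$\mu_D[e^{cN}]\le\sum_{n\ge0}(eC_d)^{|S_0|+n}\delta^{n/2}\le C^{|S_0|}.$$
A second use of Jensen's inequality gives the first bound in (4). For the second, the infinite component $\mathcal U$ has label zero, so no open path from $K_0$ enters $\mathcal U\setminus K$. ∎

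### 5.2. Changing one site

Two distinct marked domains are *neighbours at $x$* if they agree outside $\{x\}$. Admissibility then forces $x$ to be $*$-adjacent to the complement of both.

**Lemma 5.2.** *If $D$ and $D'$ are neighbours at $x$, then the laws of $h$ outside $x+\Lambda_n$ under $\mu_D$ and $\mu_{D'}$ differ by at most $Ce^{-cn}$ in total variation.*

*Proof.* By the triangle inequality, we may assume that $D'$ is $D$ with $x$ removed. Apply (4) with $K_0=3B$, where $B$ is the block of $x$. This shows that $\operatorname{diam}\mathcal C_x$ has exponential tails under $\mu_D$.

Couple the two laws of $(|h|,\omega)$ monotonically. Consider the integers $|h_yh_{y'}|\mathbf 1[y'\in\mathcal C_y]$, for $y,y'$ at $\ell^\infty$-distance $n$ from $x$. They are ordered in the coupling. By Lemma 4.3 and Cauchy–Schwarz, they all agree except with probability $Ce^{-cn}$. When they agree, the signs can be chosen so that the two fields agree on the sphere. The Markov property completes the proof. ∎

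### 5.3. Proof of Theorem 2.5

We choose a large integer $R$, then a small $\eta\le1/2$, and then a small $z_0$. For $|z|\le z_0$, we prove the following by induction on $n$: for marked domains with at most $n$ sites, $\Phi$ does not vanish, and
$$|\Phi(D)/\Phi(D')-1|\le\eta\quad\text{whenever $D$ and $D'$ are neighbours.}\tag{5}$$
The empty domain has $\Phi=1$. Every nonempty marked domain has a smaller neighbour, obtained by removing a site adjacent to $V^c$. It is therefore enough to consider two neighbours $D,D'$ at a site $x$.

Let $S_0$ be the cube of $s:=(2R+1)^d$ blocks centred at the block of $x$. Removing $K_0$ from $D$ or $D'$ gives the same marked domain $D_0$, which has fewer than $n$ sites. Run the exploration and set $\rho:=\Phi(D_K)/\Phi(D_0)$.

We can pass from $D_K$ to $D_0$ in at most $C|K|$ steps between neighbours, all contained in $V\setminus K_0$:

1. Set $\alpha$ and $\zeta$ to zero at the sites adjacent to $K$.
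2. Add the sites of $(V\cap K)\setminus K_0$ with zero coefficients, reversing an order in which $K$ grows $*$-connectedly from $K_0$.
3. Restore the coefficients of $D_0$.

The induction hypothesis gives $|\rho-1|\le e^{C\eta N}-1$. If $\eta s$ and $|z|s$ are small, then (4) yields
$$\mu_D[|\rho-1|^2]^{1/2}\le C\eta s,\qquad\mu_D\big[|e^{-zH_K}-1|\,|\rho|\big]\le C|z|s,$$
and likewise for $D'$.

For both domains, $\rho$ is the same function of $(h,u)$ outside $x+\Lambda_{(R-1)L}$. Lemma 5.2 and Cauchy–Schwarz give $|\mu_D[\rho]-\mu_{D'}[\rho]|\le C\eta se^{-cR}$. By (3),
$$\Big|\frac{\Phi(D)}{\Phi(D_0)}-1\Big|+\Big|\frac{\Phi(D')}{\Phi(D_0)}-1\Big|\le C(\eta+|z|)s,\qquad\frac{|\Phi(D)-\Phi(D')|}{|\Phi(D_0)|}\le C\eta se^{-cR}+C|z|s.$$
Choose $R$, $\eta$ and $z_0$, in this order, so that the two right-hand sides are at most $1/2$ and $\eta/2$. This closes the induction.

When $\alpha=\zeta=0$, we have $\Phi(D)=Z_{V,\beta+z}/Z_{V,\beta}$. Remove the sites of $V$ one at a time and apply (5). ∎

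# Part II. The Peierls estimate

Unless stated otherwise, constants in this part depend only on $d$ and $\beta$. Those in Sections 6 and 7, and in Lemmas 8.1 and 8.2, are uniform for $\beta$ in compact subsets of $(0,\infty)$.

## 6. Peierls: Two replicas

We use Ginibre's duplication [Gin70], in the form it takes for Gaussians on lattices [RS17].

Let $D$ be Gaussian, let $\mathbb L\subset\mathbb Z^V$ be a subgroup of finite index, and let $a\in\mathbb Z^V$ and $f\in\mathbb R^V$. Sample $h\in\mathbb L+a$ with weight $\mu_D(h)e^{\langle f,h\rangle}$. Independently, sample $h'\in\mathbb L$ with weight $\mu_D(h')$.

Set $h^\pm:=h\pm h'$. The pair $(h^+,h^-)$ ranges over all pairs in $\mathbb L+a$ that are congruent modulo $2\mathbb L$. By the parallelogram law, its weight has the form $w(h^+)w(h^-)$. Thus $h^+$ and $h^-$ are i.i.d. given their common class modulo $2\mathbb L$. Let $v\in\mathbb R^V$ be their conditional mean. For every linear $X$,
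$$\mathbb E[X(h)^2]-\mathbb E[X(h')^2]=\mathbb E[X(h^+)X(h^-)]=\mathbb E[X(v)^2].\tag{6}$$

The next lemma bounds an energy difference from below by an order parameter, in the spirit of Lebowitz and Pfister [LP81].

**Lemma 6.1.** *For every $r$-block $B$,*
$$\big|\mathbb E[e^{2\pi i\bar h_B}]-\mathbb E[e^{2\pi i\bar h'_B}]\big|^2\le Cr^{2-d}\sum_{e\subset B}\mathbb E[(\nabla_ev)^2].$$

*Proof.* Fix $x\in B$ and let $X(g):=2\pi(\bar g_B-g_x)$. Set $\psi(t):=\mathbb E[e^{itX(h)}]$ and $\varphi(t):=\mathbb E[e^{itX(h')}]$. Since the heights are integers, the left-hand side is $|\psi(1)-\varphi(1)|^2$.

Let $|\cdot|_*$ be the norm dual to the quadratic form of $D$. By transience, $|X|_*\le C$. Poisson summation, followed by pairing $p$ with $-p$, gives for $t\in[0,1]$
$$\varphi(t)=\frac{\sum_{p\in2\pi\mathbb L^*}e^{-|p+tX|_*^2/2}}{\sum_{p\in2\pi\mathbb L^*}e^{-|p|_*^2/2}}\ge e^{-|X|_*^2/2}\ge c .$$
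Conditional independence gives
$$|\psi'\varphi-\psi\varphi'|(t)=\big|\mathbb E[X(h^+)e^{itX(h^-)}]\big|\le\mathbb E[X(v)^2]^{1/2}.$$
Integrating $(\psi/\varphi)'$ over $[0,1]$ yields $|\psi(1)-\varphi(1)|^2\le C\,\mathbb E[(\bar v_B-v_x)^2]$. Average over $x\in B$ and apply the Poincaré inequality. ∎

**Lemma 6.2.** *For $L$ large, every domain $D$ and every finite set $S$ of $L$-blocks,*
$$\mu_D\big[\operatorname{dist}(\bar h_B,\mathbb Z)\ge L^{-1/4}\text{ for all }B\in S\big]\le e^{-c\sqrt L|S|}.$$

*Proof.* We may take $D$ Gaussian. Let $\mathbb L:=\{h:\bar h_B\in\mathbb Z\text{ for all }B\in S\}$. The event is a union of at most $L^{d|S|}$ cosets $\mathbb L+a$. For one of them, put $q(\beta'):=\mu_{D,\beta'}[\mathbb L+a]/\mu_{D,\beta'}[\mathbb L]$. By Poisson summation, $q\le1$. By (6) and Lemma 6.1 with $f=0$,
$$-(\log q)'=\tfrac12\mathbb E|\nabla v|^2\ge cL^{d-2}L^{-1/2}|S|\qquad\text{on }[\beta/2,\beta].$$
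Integrate, and sum over the cosets. ∎

## 7. Peierls: Sums along connected sets

Call an event *$p$-rare on a box $Q$* if its indicator is at most
$$\int e^{\langle g,\nabla h\rangle-|g|^2/2\beta}\,\nu(dg),$$
for some positive measure $\nu$ of mass at most $p$ on functions $g$ of the edges inside $Q$. We use three properties.

- The parameter $p$ is subadditive under unions.
- The event $\{|\langle g,\nabla h\rangle|\ge s\}$ is $2e^{-\beta s^2/2|g|^2}$-rare.
- By Lemma 4.1, $n$ events that are $p$-rare on disjoint boxes occur together with probability at most $p^n$, in every domain.

For an $r$-block $b$ inside the $2r$-block $b'$, set $Z_b:=\sqrt r\,(\bar h_b-\bar h_{b'})$. Since $d\ge3$, the Poincaré inequality gives $Z_b=\langle g_b,\nabla h\rangle$, with $g_b$ supported in $b'$ and $|g_b|\le C$. Hence, at each scale,
$$\Big|\sum_b\xi_bg_b\Big|^2\le C\sum_b\xi_b^2.\tag{7}$$

**Lemma 7.1.** *Let $1\le\ell\le L$, let $Q$ be a box made of $L$-blocks, and let $x\in Q$ and $s\ge0$. The event that some connected set $A$ with $x\in A\subset Q$ satisfies*
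$$\sum_{y\in A}\big(\bar h_\ell(y)-\bar h_L(y)\big)^2>C\ell^{-1/4}|A|+s$$
*is $Ce^{-cs^c}$-rare on $Q$.*

*Proof.* Write $b_r(y)$ for the $r$-block of $y$. By Cauchy–Schwarz, the left-hand side is at most
$$C\sum_{\ell\le r<L}r^{-3/4}\sum_{y\in A}Z_{b_r(y)}^2.$$
Call an $r$-block *large* if $Z_b^2>M\sqrt r$, where $M$ is a large constant. Let $E_r$ be the event that, for some $A$ as above, the sum of $Z_b^2$ over the large $r$-blocks meeting $A$ exceeds $(|A|+s')r^{-d}$. If no $E_r$ occurs, the last display is at most $C\ell^{-1/4}|A|+Cs'$. We take $s'=s/C$.

Fix $k$ blocks at scale $r$, and let $T$ be the sum of their $Z_b^2$. Then $e^{\lambda T}$ is the mean of $\exp(\sqrt{2\lambda}\sum\xi_bZ_b)$ over standard Gaussians $\xi_b$. By (7), for a small constant $\lambda$, the event $\{T\ge t\}$ is $2^ke^{-\lambda t}$-rare.

A connected set of size $n$ containing $x$ is covered by a walk of length at most $2n$ from $x$. Any $k$ blocks meeting it are therefore specified by $k$ vectors of total $\ell^1$-length at most $2n$. For every $\theta\in(0,1]$, there are at most $e^{2n\theta}(3/\theta)^{dk}$ such sequences.

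On $E_r$, some such choice with $k\ge1$ has $2T\ge kM\sqrt r+(n+s')r^{-d}$. Take $\theta=\lambda r^{-d}/8$. Then $E_r$ is rare with parameter
$$\sum_{n,k\ge1}\big(Cr^{d^2}e^{-\lambda M\sqrt r/2}\big)^ke^{-\lambda(n+2s')r^{-d}/4}\le Ce^{-\sqrt r-csr^{-d}} .$$
Summing over $r$ proves the lemma. ∎

Define
$$J_\ell(A):=\sum_{y\in A}|h_y|\,|\bar h_\ell(y)|\ \le\ \ell^{-1/8}W(A)+\ell^{1/8}\sum_{y\in A}\bar h_\ell(y)^2.\tag{8}$$
In a finite domain, $\bar h_L\to0$ as $L\to\infty$. Apply Lemma 7.1 at the scales $1$ and $\ell$, and let $L\to\infty$. We obtain a constant $C_0$ such that, for all finite connected $A\ni x$,
$$W(A)\le C_0|A|+R_x,\qquad J_\ell(A)\le C_0\ell^{-1/8}|A|+R_{x,\ell}.\tag{9}$$
Here $R_x$ and $R_{x,\ell}$ are the smallest nonnegative variables for which (9) holds. For fixed $\ell$, all their moments are bounded uniformly in $D$ and $x$. By monotone convergence, the bounds on $R_x$ also hold under $\mu_\beta$.

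## 8. Peierls: A single cluster

### 8.1. Finite mean

**Lemma 8.1.** *We have $\mu_\beta[(1+h_0^2)W(\mathcal C_0)]\le C$.*

*Proof.* Fix $\ell$ with $4\pi C_0\ell^{-1/8}\le1/2$. Let $\Lambda$ be a cube of $\ell$-blocks and let $\mu$ be the measure of $(\Lambda,0,0)$. Set $M:=\sum_xh_x$ and $\chi:=\mu[M^2]/|\Lambda|$, regarded as a function of the inverse temperature.

Apply Lemma 6.1 with $\mathbb L=\mathbb Z^\Lambda$ and $f\equiv\lambda$. By (6), $\mathbb E|\nabla v|^2=-\lambda^2|\Lambda|\chi'+o(\lambda^2)$. Summing over the $\ell$-blocks and letting $\lambda\to0$ gives
$$\sum_B\mu[M\sin(2\pi\bar h_B)]^2\le-C|\Lambda|\chi'.\tag{10}$$

Let $q(s):=s-\sin(2\pi s)/2\pi$, so that $|q(s)-q(s')|\le2\pi(|s|+|s'|)|s-s'|$. For a cluster $\mathcal C$, let $M_{\mathcal C}:=\sum_{x\in\mathcal C}h_x$, and let $h^{\mathcal C}$ be $h$ with the sign of $\mathcal C$ reversed. Sign symmetry gives
$$\ell^d\sum_B\mu[Mq(\bar h_B)]=\frac{\ell^d}2\sum_B\mu\Big[\sum_{\mathcal C}M_{\mathcal C}\big(q(\bar h_B)-q(\bar h^{\mathcal C}_B)\big)\Big]\le4\pi\mu\Big[\sum_{\mathcal C}|M_{\mathcal C}|J_\ell(\mathcal C)\Big].$$
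We have $|M_{\mathcal C}||\mathcal C|\le M_{\mathcal C}^2$ and $\mu[\sum_{\mathcal C}M_{\mathcal C}^2]=\chi|\Lambda|$. By (9), the right-hand side is at most
$$\frac\chi2|\Lambda|+4\pi\sum_{x\in\Lambda}\mu[(C_0+R_x)R_{x,\ell}]\le\Big(\frac\chi2+C\Big)|\Lambda|.$$

Since $\ell^d\sum_B\mu[M\bar h_B]=\chi|\Lambda|$, the average of $\mu[M\sin(2\pi\bar h_B)]$ over $B$ is at least $\pi\chi-C$. Thus (10) gives $-\chi'\ge c(\chi-C)_+^2$ on $[\beta/2,\beta]$. This bounds $\chi(\beta)$ independently of $\Lambda$.

The average of $\mu[|\mathcal C_x|]$ over $\Lambda$ is at most $\chi+1$. Letting $\Lambda\uparrow\mathbb Z^d$ gives $\mu_\beta[|\mathcal C_0|]\le C$. Finally, mass transport and (9) give
$$\mu_\beta[(1+h_0^2)W(\mathcal C_0)]=\mu_\beta\big[W(\mathcal C_0)^2/|\mathcal C_0|\big]\le2\mu_\beta\big[C_0^2|\mathcal C_0|+R_0^2\big].\qquad∎$$

### 8.2. The effect of a mass

We use Hutchcroft's ghost-field argument [Hut20] for the OSSS inequality [OSSS05, DRT19]. Extensions of that inequality to random couplings, and comparisons between its covariances and a derivative, appear in [GKP24, PV26]. We prove the version that we need.

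**Lemma 8.2.** *Let $t\in(0,1]$, and suppose that $m_y\ge t$ for all $y\in V$. Then*
$$\mu_D[|\mathcal C_x|\ge n]\le\frac Cne^{-ctn}.$$
*Moreover, there is $\kappa>0$ such that $\mu_D[e^{2\kappa t|\Gamma(A)|}]\le C^{|A|}$ for all $A\subset V$.*

*Proof.* The second statement follows from the first by revealing the clusters one at a time. For the first, we may assume that $\alpha=0$ and $m\equiv t$.

For $0\le s\le t/(d+1)$, let $\mu$ be the measure with inverse temperature $\beta+s$ and mass $t-(d+1)s$. Its weight is
$$\exp\Big((\beta+s)\sum_{yz}h_yh_z-(d\beta+t-s)\sum_yh_y^2\Big).$$
Let $a:=|h|$ and $F:=\mathbf 1[|\mathcal C_x|\ge n]$. Let $(X_i)$ list the coordinates $a_y$ and $\omega_e$.

*Step 1: $\partial_s\mu[F]\ge\tanh(\beta)\sum_i\operatorname{Cov}(F,X_i)$.* We have
$$\partial_s\mu[F]=\mu\big[\partial_s\mu[F|a]\big]+\operatorname{Cov}\Big(\mu[F|a],\ \sum_ya_y^2+\sum_{yz}\mu[h_yh_z|a]\Big).$$
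For $e=yz$, put $k:=a_ya_z$ and $p:=1-e^{-2(\beta+s)k}$. The FK derivative formula gives
$$\partial_s\mu[F|a]=\sum_{e:\,k\ge1}\frac{2k}p\operatorname{Cov}(F,\omega_e|a)\ge\sum_e\operatorname{Cov}(F,\omega_e|a).$$
Let $\sigma$ be the Ising correlation across $e$. Then $\mu[h_yh_z|a]=k\sigma$ and $\mu[\omega_e|a]=p(1+\sigma)/2$.

The function $k\sigma-\tanh(\beta)\mu[\omega_e|a]$ is increasing in $a$. Indeed, $\sigma$ is increasing, and $p\le k$ handles the case where $k$ is unchanged. If $k$ increases, then $k\sigma$ increases by at least $\tanh\beta$. The function $a_y^2-a_y$ is also increasing. Step 1 follows from the FKG inequality.

*Step 2: a decision tree inequality.* Consider a decision tree that queries an edge only after both of its endpoints. Suppose that it determines a $\{0,1\}$-valued function $G$, and queries $X_i$ with probability $\delta_i$. We claim that
$$\operatorname{Cov}(F,G)\le2\sum_i\delta_i\operatorname{Cov}(F,X_i).\tag{11}$$
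In any such order, the law of the next coordinate is stochastically increasing in the revealed values. This follows from the proof of Lemma 4.2, with the revealed open edges contracted and the revealed closed edges deleted.

Continue the tree until it has queried all coordinates. Let $i_1,i_2,\dots$ be the order and $\tau$ the original stopping time. Generate $X$ in this order by conditional quantiles from independent uniforms $w_1,w_2,\dots$. Take an independent copy $w'$. For $0\le k\le\tau$, generate $X^k$ in the same order from
$$(w'_1,\dots,w'_k,\ w_{k+1},\dots,w_\tau,\ w'_{\tau+1},\dots).$$
Each uniform is fresh when it is used. Thus $X^0\sim\mu$ and $G(X^0)=G(X)$, while $X^\tau\sim\mu$ independently of $w$. Hence
$$\operatorname{Cov}(F,G)\le\mathbb E\sum_{k\le\tau}|F(X^{k-1})-F(X^k)|.$$

Condition on $w_1,\dots,w_{k-1}$, with $k\le\tau$ and $i_k=i$. Then $X^{k-1}\sim\mu$, and $X^k\sim\mu$ even given $w_k$. These two configurations are ordered, and they coincide if they agree at $i$. Since the coordinates are integers, the $k$-th term is at most
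$$\big(F(X^{k-1})-F(X^k)\big)\big(X_i^{k-1}-X_i^k\big).$$
The two diagonal products have mean $\mu[FX_i]$. Given $w$, all four factors are increasing in $w'$. Moreover, $\mathbb E[X_i^k|w]=\mu[X_i]$, and $\mathbb E[X_i^{k-1}|w]$ depends only on $w_1,\dots,w_k$. By Harris' inequality, each cross product has mean at least $\mu[F]\mu[X_i]$. This proves (11).

*Step 3.* Mark each site independently with probability $1/n$. Let $G$ indicate that $\mathcal C_x$ contains a mark, and determine $G$ by exploring the clusters of the marked sites. Average (11) over the marks. By Lemma 8.1, the averages of $\delta_i$ and $\mu[G]$ are at most $C/n$. The average of $\mu[FG]$ is at least $(1-e^{-1})\mu[F]$. Together with Step 1, this gives
$$\partial_s\mu[F]\ge(cn-C)\mu[F].$$
At $s=t/(d+1)$, Markov's inequality gives $\mu[F]\le C/n$. Integrate back to $s=0$. ∎

### 8.3. Differentiating the probability of a state

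Fix $P\ge1$, and let $0\le t\le t_0:=\min(1,\beta/4P)$. Let $\mu_D^t$ be the measure at inverse temperature $\beta_t:=\beta-2Pt$, with all masses increased by $t$. Its open edges are defined using $\beta_t$. The law of its heights has density proportional to $e^{tY}$ with respect to $\mu_D$, where
$$Y:=P|\nabla h|^2-\sum_xh_x^2.$$
For $A\subset V$, let $\pi_t(\gamma)$ be the $\mu^t_D$-probability that $\Gamma=\Gamma(A)$ is in the state $\gamma$. Set $\lambda_t(\gamma):=\partial_t\log\pi_t(\gamma)$.

**Lemma 8.3.** *For all $P\ge1$ and $\varepsilon>0$ there is $t\in(0,t_0]$ such that, for all $D$, $A$ and $\gamma$,*
$$\log\frac{\pi_t(\gamma)}{\pi_0(\gamma)}\ge t\lambda_0(\gamma)-\varepsilon tW(\Gamma).$$

*Proof.* Constants in this proof may depend on $P$. Call $O$ *basic* if it is $|h_x|$, $h_x^2$, or $h_xh_y$ with $x\sim y$. Then $Y$ is a combination of basic observables with bounded coefficients. Set
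$$\tau(n):=\sup_{t,D,x}\mu^t_D\big[W(\mathcal C_x);\,|\mathcal C_x|\ge n\big].$$
By Lemma 8.1, $\tau(0)\le C$.

*Step 1: two summability bounds.* If $D'\preceq D$ agree outside $A'$, then Lemma 4.3 gives
$$\sum_{O:\ \operatorname{dist}(\operatorname{supp}O,A')\ge n}\big|\mu^t_D[O]-\mu^t_{D'}[O]\big|\le C|A'|\tau(n),\tag{12}$$
where the sum is over basic observables.

Now fix a basic $O$, and condition on the state $\gamma'$ of $\Gamma':=\Gamma(\operatorname{supp}O)$. The conditional mean of a basic $O'$ is $\mu^t_{D_{\gamma'}}[O']$, unless $\operatorname{supp}O'\subset\Gamma'$. By (12) with $n=0$,
$$\sum_{O'}|\operatorname{Cov}^t_D(O,O')|\le C\mu^t_D[|O|\,W(\Gamma')]\le C.\tag{13}$$
For the last bound, use $|O|\le h_x^2+h_y^2$ and Lemma 8.1. The contribution of $h_x^2W(\mathcal C_y\setminus\mathcal C_x)$ is bounded by conditioning on $\mathcal C_x$.

*Step 2: the logarithmic derivative.* Put $n_y:=\sum_{x\in\Gamma,\,x\sim y}|h_x|$. By (2),
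$$\pi_t(\gamma)=w_t(\gamma)\,Z_t(D_\gamma)/Z_t(D).$$
Here $Z_t$ denotes the partition function, and $D_\gamma$ has coefficients $\alpha_y+\beta_tn_y$. The factor $w_t(\gamma)$ is the product of the weights of the sites and edges in $\Gamma$, and of $e^{-\beta_th_x^2/2}$ for each edge leaving $\Gamma$ from $x$. The first two derivatives of $\log w_t(\gamma)$ are at most $CW(\Gamma)$ in absolute value. With $Y':=2P\sum_yn_y|h_y|$,
$$\lambda_t(\gamma)=\partial_t\log w_t(\gamma)+\mu^t_{D_\gamma}[Y]-\mu^t_D[Y]+\mu^t_{D_\gamma}[Y'].\tag{14}$$
Let $A'$ consist of $\Gamma$ and its neighbours. By (12),
$$|\lambda_t(\gamma)|\le CW(\Gamma).\tag{15}$$

Let $Y_n$ collect the terms of $Y$ at distance less than $n\ge1$ from $A'$. The other terms contribute at most $C\tau(n)W(\Gamma)$ to (14). The rest of (14) has derivative
$$\partial_t^2\log w_t(\gamma)+\operatorname{Cov}^t_{D_\gamma}(Y_n+Y',Y+Y')-\operatorname{Cov}^t_D(Y_n,Y).$$
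By (13) and $\sum_yn_y^2\le CW(\Gamma)$, this is at most $Cn^dW(\Gamma)$ in absolute value. Therefore
$$|\lambda_t(\gamma)-\lambda_0(\gamma)|\le C\big(tn^d+\tau(n)\big)W(\Gamma).$$
It remains to prove that $\tau(n)\to0$.

*Step 3: uniform integrability.* Let $t>0$ and $M\ge1$. Split the event $\{|\mathcal C_x|\ge n\}$ into three parts.

- If $W(\mathcal C_x)>2C_0|\mathcal C_x|$, then $R_x\ge W(\mathcal C_x)/2\ge C_0n$. This part contributes at most $C/n$.
- If $W(\mathcal C_x)\le2C_0|\mathcal C_x|$ and $|\mathcal C_x|\ge M/t$, then Lemma 8.2 bounds the contribution by $Ce^{-cM}$.
- Otherwise $W(\mathcal C_x)\le2C_0M/t$. By (15), each such state has $\pi_t\le e^{CM}\pi_0$.

Including the case $t=0$, we obtain
$$\tau(n)\le C/n+Ce^{-cM}+e^{CM}\mu_\beta\big[W(\mathcal C_0);\,|\mathcal C_0|\ge n\big].$$
Let $n\to\infty$, using Lemma 8.1, and then let $M\to\infty$. ∎

## 9. Peierls: The response to sources

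**Proposition 9.1.** *There is a constant $C_1$ such that, for every scale $\ell$ and every $\varepsilon>0$, the following holds with some $C_{\ell,\varepsilon}<\infty$.*

*Let $D$ be Gaussian, and let $f$ be supported in $A\subset V$. Suppose that $k\ge|A|$ and that $\langle f,g\rangle^2\le k|\nabla g|^2$ for all $g\in\mathbb R^V$. Let $\mu^f\propto e^{\langle f,h\rangle}\mu_D$ and $\Gamma:=\Gamma(A)$. Then*
$$\mu^f[|\Gamma|]\le C_{\ell,\varepsilon}\,k+C_1\,\mu^f\big[\varepsilon W(\Gamma)+J_\ell(\Gamma^\circ)\big],$$
*where $\Gamma^\circ$ is the set of sites of $\Gamma$ whose $\ell$-block is contained in $V$.*

*Proof.* Choose $P=P(\ell)\ge1$ such that, for every $\ell$-block $B$ and every $g\in\mathbb R^V$,
$$\sum_{x\in B}g_x^2\le P\sum_{e\subset B}(\nabla_eg)^2+\ell^d\,\bar g_B^{\,2}\,\mathbf 1[B\subset V].$$
This is the Poincaré inequality, since $g$ vanishes somewhere in $B$ if $B\not\subset V$. Apply it to the profile $v$ of Section 6, with $\mathbb L=\mathbb Z^V$. By (6),
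$$\mu^f[Y]-\mu_D[Y]\ge-\ell^d\sum_{B\subset V}\big(\mu^f[\bar h_B^2]-\mu_D[\bar h_B^2]\big).$$

The state $\gamma$ of $\Gamma$ determines $\langle f,h\rangle$. Under $\mu^f$, the field outside $\Gamma$ therefore still has conditional law $\mu_{D_\gamma}$. Thus $\bar h_B$ has conditional mean $\ell^{-d}\sum_{x\in\Gamma\cap B}h_x$. Its conditional variance is $\mu_{D_\gamma}[\bar h_B^2]\le\mu_D[\bar h_B^2]$. It follows that
$$\ell^d\big(\mu^f[\bar h_B^2]-\mu_D[\bar h_B^2]\big)\le\mu^f\Big[\bar h_B\sum_{x\in\Gamma\cap B}h_x\Big]\le\mu^f[J_\ell(\Gamma\cap B)].$$
Computing $\partial_t\log\mu_D^t[e^{\langle f,h\rangle}]$ at $t=0$ in two ways, we obtain
$$\mu^f[\lambda_0(\gamma)]=\mu^f[Y]-\mu_D[Y]\ge-\mu^f[J_\ell(\Gamma^\circ)].\tag{16}$$

Take $t$ from Lemma 8.3. Take $\kappa$ from Lemma 8.2, valid on $[\beta/2,\beta]$; it does not depend on $\ell$ or $\varepsilon$. Cauchy–Schwarz and Lemmas 4.1 and 8.2 give
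$$e^{Ck}\ge\mu^t_D\big[e^{\langle f,h\rangle+\kappa t|\Gamma|}\big]=\mu_D[e^{\langle f,h\rangle}]\;\mu^f\Big[\frac{\pi_t(\gamma)}{\pi_0(\gamma)}e^{\kappa t|\Gamma|}\Big].$$
By symmetry, the first factor on the right is at least one. Jensen's inequality, Lemma 8.3 and (16) now yield
$$Ck\ge t\,\mu^f\big[\kappa|\Gamma|-\varepsilon W(\Gamma)-J_\ell(\Gamma^\circ)\big].$$
This proves the proposition with $C_1=1/\kappa$. ∎

## 10. Peierls: Proof of Proposition 4.5

By the mixture representation, we may assume that $D$ is Gaussian, that $V^c$ is $*$-connected, and that $m$ is supported on the sites adjacent to $V^c$. Let $C_2$ be a large constant, fixed below independently of $\ell$. Choose $\ell$ and $\varepsilon\le1$ such that
$$C_1C_2(\varepsilon+\ell^{-1/8})\le\tfrac12 .\tag{17}$$
Other constants may now depend on $\ell$ and $\varepsilon$, and $L$ is taken large.

### 10.1. Regular blocks

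For an $L$-block $B$, let $B'$ be a fixed corner block of $5B$, and set $j:=j(B')$. Call $B$ *regular* if:

- **(R1)** every $L$-block in $5B$ has average within $2L^{-1/4}$ of $j$;
- **(R2)** $j=0$ or $3B\subset V$;
- **(R3)** for every connected $A\subset3B$, the field $h-j$ satisfies
$$W(A)\le C_2|A|+\sqrt L,\qquad J_\ell(A)\le C_2\ell^{-1/8}|A|+\sqrt L.$$

We claim that if $\operatorname{dist}(\bar h_{B'},\mathbb Z)<L^{-1/4}$, then $B$ is regular outside an event that is $e^{-L^c}$-rare on $5B$.

For (R1), the difference of two block averages has the form $\langle g,\nabla h\rangle$ with $|g|^2\le C/L$. We exclude the event that one of these differences exceeds $L^{-1/4}$.

For (R3), apply Lemma 7.1 at the scales $1$ and $\ell$, with $s=L^{1/4}$, for every $x\in3B$. Then use (R1) and (8). This fixes $C_2$.

For (R2), suppose that $V^c$ meets $3B$. Being $*$-connected and infinite, it contains $L$ sites of $5B$ with distinct values of one coordinate. Let $\nu$ be the uniform measure on these sites. Then $\nu(h)=0$, and $\nu(b)\le r/L$ for every $r$-block $b$. By (7),
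$$-\nu(\bar h_L)=\sum_{r<L}r^{-1/2}\sum_b\nu(b)Z_b=\langle g,\nabla h\rangle\quad\text{with}\quad|g|\le CL^{-1/2}\log L.$$
We exclude the event $\{|\nu(\bar h_L)|\ge1/2\}$. Then (R1) forces $j=0$. This proves the claim.

Call a set $S$ of blocks *separated* if the cubes $5B$, $B\in S$, are disjoint. If all its blocks are irregular, then at least half of them have $\operatorname{dist}(\bar h_{B'},\mathbb Z)\ge L^{-1/4}$, or at least half realise the rare event. Lemma 6.2 and a union bound over subsets give, with a smaller $c$,
$$\mu_D[\text{all blocks of }S\text{ are irregular}]\le e^{-L^c|S|}.\tag{18}$$

### 10.2. Clusters entering a block

Let $\mathcal F_B$ be generated by the heights outside $Q:=Q(B)$. Call $B$ *suspect* if $\mu_D[B\text{ is irregular}\mid\mathcal F_B]\ge L^{-10d}$.

**Lemma 10.1.** *If $B$ is not suspect, then $\mu_D[B\text{ is bad}\mid\mathcal F_B]\le1/L$.*

*Proof.* Write $\mathbb E$ for the conditional expectation. The integer $j$ is $\mathcal F_B$-measurable. Since regularity has positive conditional probability, (R2) holds and $|h-j|\le L$ on $3B\setminus Q$. If $j\ne0$, then $3B\subset V$ and $Q$ carries no mass. We may therefore subtract $j$ from the field and assume that $j=0$.

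*An a priori bound.* The conditional law on $V\cap Q$ has the form $\mu^f$ of Proposition 9.1, with $k\le CL^{d+1}$. Lemma 4.1 gives $\mathbb E[e^{\pm h_x}]\le e^{CL^{d+1}}$, and hence $\mathbb E[W(Q)^2]\le CL^{6d+4}$. By Cauchy–Schwarz,
$$\mathbb E[W(Q);\,B\text{ is irregular}]\le CL^{2-2d}\le L^{-3}.\tag{19}$$

*One shell.* Let $Q_n$ be the set of sites within $\ell^\infty$-distance $n$ of $B$. Let $\mathcal O$ consist of $Q^c$ and all sites joined to it by an open path. Set
$$F(n):=\mathbb E\Big[\sum_{x\in\mathcal O\cap Q_n}h_x^2\Big].$$
Fix $0\le n<L/2$. Let $\mathcal O_n$ consist of $Q^c$ and all sites joined to it by an open path avoiding $Q_n$. Condition on $\mathcal O_n$ and its heights, and set $V':=(V\cap Q)\setminus\mathcal O_n$.

The edges from $\mathcal O_n$ to $V'\setminus Q_n$ are closed, so by (2) they contribute terms $\alpha_y|h_y|$. The edges from $\mathcal O_n$ to $Q_n$ are unconstrained, and contribute the field
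$$f_y:=\beta\sum_{x\in\mathcal O_n,\,x\sim y}h_x,\qquad y\in V\cap Q_n .$$
The conditional law is thus a mixture of measures $\mu^f$ for Gaussian domains on $V'$.

Let $A$ be the set of sites of $V\cap Q_n$ adjacent to a site of $\mathcal O_n$ with nonzero height. Each site outside $Q_n$ has at most one neighbour in $Q_n$. The hypotheses of Proposition 9.1 therefore hold with
$$k:=(1+\beta^2)\sum_{x\in\mathcal O_n\cap Q_{n+1}}h_x^2,\qquad\text{and}\qquad\mathbb E[k]\le C\big(F(n+1)-F(n)\big).$$
Let $\Gamma$ be the union of the clusters of $A$ inside $V'$. An open path that leaves $\mathcal O_n$ for the last time must enter $A$. Hence $\mathcal O\cap Q_n\subset\Gamma$.

The set $\Gamma$ consists of at most $k$ clusters. Moreover, $J_\ell(\Gamma^\circ)$ involves only blocks inside $V'$, so it may be computed from the original field. If $B$ is regular, then (R3) and (17) give
$$W(\Gamma)\le C_2|\Gamma|+k\sqrt L,\qquad C_1\big(\varepsilon W(\Gamma)+J_\ell(\Gamma^\circ)\big)\le\tfrac12|\Gamma|+Ck\sqrt L.$$
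In every case, $W(\Gamma)$ and $J_\ell(\Gamma^\circ)$ are at most $W(Q)$.

Average Proposition 9.1 over the conditioning and the mixture, and use (19). This bounds first $\mathbb E[|\Gamma|]$, and then $\mathbb E[W(\Gamma)]$, by $C\sqrt L\,\mathbb E[k]+CL^{-3}$. Therefore
$$F(n)\le C\sqrt L\,\big(F(n+1)-F(n)\big)+CL^{-3}.$$

*Iteration.* Iterating over $n<L/2$, and using $F(L/2)\le CL^{3d+2}$, we obtain
$$F(0)\le CL^{-3}+CL^{3d+2}e^{-c\sqrt L}.$$
Every site of $\mathcal O\cap B$ has nonzero height, so $F(0)$ bounds the probability that $\mathcal O$ meets $B$. A regular block that $\mathcal O$ does not meet is not bad. ∎

### 10.3. Conclusion

Let $S$ be separated, and condition on the heights outside $\bigcup_{B\in S}Q(B)$. By the Markov property, the configurations in the cubes $5B$ are then independent. Each has the same law as it has given $\mathcal F_B$. Hence (18) implies
$$\mu_D[\text{all blocks of }S\text{ are suspect}]\le\big(L^{10d}e^{-L^c}\big)^{|S|},$$
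and the same bound holds for every subset of $S$. By Lemma 10.1,
$$\mu_D[\text{all blocks of }S\text{ are bad}]\le\mu_D\Big[\prod_{B\in S}\big(L^{-1}+\mathbf 1[B\text{ is suspect}]\big)\Big]\le\big(L^{-1}+L^{10d}e^{-L^c}\big)^{|S|}.$$
Every finite set of blocks has a separated subset containing a proportion at least $5^{-d}$ of its elements. Taking $L$ large proves Proposition 4.5, and with it Theorems 2.2, 2.4 and 2.5. ∎
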